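\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Sym}{\mathfrak S}
\DeclareMathOperator*{\avg}{avg}
\numberwithin{equation}{section}
\title{Gaussian-efficient vertex isoperimetry\\ for graph powers, slices and permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The vertex-isoperimetric problem asks how few neighbors a set of prescribed size can have. Harper solved it for the discrete cube, but for most high-dimensional graphs the answer has been known at best up to a constant factor. We determine it up to a factor $1+o(1)$ in three families. For fixed $a\in(0,1)$, the smallest boundary of a set of density $a$ has density $(1+o(1))\,\phi(\Phi^{-1}(a))/\sigma$. For the $n$th Cartesian power of any connected graph, $\sigma^2$ is $n$ times its spread constant. For the $k$-subsets of an $n$-set, $\sigma^2=k(n-k)/(4n)$, which proves an asymptotic form of a conjecture of Bollob\'as and Leader. For permutations joined by transpositions, $\sigma^2=n/12$, and the permutations with few excedances are asymptotically optimal. The lower bounds are explicit at every $n$. All three follow from one inequality, modeled on the Gaussian continuation supermartingale of Ramdas and Martinez-Taboada, in which each exposed coordinate is charged only the variance that it actually produces. We also obtain the limiting measure of neighborhoods of radius of order $\sigma$, and the vertex expansion constant $(1+o(1))\sqrt{2/\pi}/\sigma$.
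\end{abstract}

\section{Introduction}

Discrete isoperimetry begins with Harper's theorem~\cite{H66} that Hamming balls have the smallest vertex boundary in the cube. Compression arguments later settled grids~\cite{BL91} and even tori~\cite{Rio}. They depend on a nested family of extremal sets, which few graphs possess. The general substitute is concentration of measure, through Maurey's martingale method~\cite{Mau} and the sharp exponents of Alon, Boppana and Spencer~\cite{ABS}.

Concentration bounds, however, do not determine the size of a boundary. Take the symmetric group $\Sym_n$, with two permutations adjacent when they differ by a transposition, and a function $g$ that changes by at most one along each edge. Exposing $\pi(1),\pi(2),\ldots$ and applying the Azuma--Hoeffding inequality gives
\[
 \mathbb P(g-\E g\ge r)\le\exp(-2r^2/n).
\]
There are two losses here. Every step pays the largest variance that its range permits, namely $1/4$, whereas we will see that $1/12$ suffices. Also, an exponential tail misses the Gaussian quantile when $r$ is of order $\sqrt n$, and it says almost nothing when $r=1$.

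Ramdas and Martinez-Taboada~\cite{RM} recently removed the same two losses from confidence intervals for a mean. Their supermartingale follows a Gaussian continuation probability and spends its variance budget on the observed squared increments. The heat equation cancels the quadratic term, a guard handles large increments, and a reserve pays the cubic remainder. We carry this design over to isoperimetry, which that paper does not consider.

\subsection{Setting, validity, and efficiency}

A graph has a finite vertex set $\Omega$ and a positive probability measure $\mu$, which is uniform unless we say otherwise. Let $N_r(A)$ be the set of vertices within distance $r$ of $A$, and put $\partial A=N_1(A)\setminus A$. A function is \emph{Lipschitz} if it changes by at most one along every edge. The \emph{spread constant} of a connected graph is the largest variance of a Lipschitz function. Write
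\[
 I(a)=\phi(\Phi^{-1}(a)),\qquad I(0)=I(1)=0,
\]
where $\phi$ and $\Phi$ are the standard normal density and distribution function.

Suppose an integer-valued Lipschitz function $f$ is locally normal with standard deviation $\sigma$. Then a set $\{f\le j\}$ of measure $a$ has boundary at most about $I(a)/\sigma$. Our target is to show that, for the right $f$, no set does better:
\begin{equation}\label{eq:target}
 \min_{|A|=m}\mu(\partial A)=(1+o(1))\,\frac{I(m/|\Omega|)}{\sigma}.
\end{equation}
Table~\ref{tab} lists the three families. In a Cartesian product, an edge changes one coordinate along an edge of its factor. The slice $J(n,k)$ consists of the vectors in $\{0,1\}^n$ with $k$ ones, and an edge exchanges a one with a zero.

\begin{table}[ht]
\centering
\caption{Variances and asymptotically optimal statistics. Here $G$ has spread constant $\sigma_G^2$, attained by a Lipschitz function $X$.}\label{tab}
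\smallskip
\begin{tabular}{lll}
\toprule
Graph & $\sigma^2$ & $f$\\
\midrule
Power $G^n$ & $n\sigma_G^2$ & $\sum_{i\le n}X(x_i)$\\
Slice $J(n,k)$ & $k(n-k)/(4n)$ & $\sum_{i\le n/2}x_i$\\
Permutations $\Sym_n$ & $n/12$ & number of excedances, $\#\{i:\pi(i)>i\}$\\
\bottomrule
\end{tabular}
\end{table}

Our lower bounds are valid for every set and every $n$. The limit $\sigma\to\infty$ enters only when we show that they are efficient in the sense of \eqref{eq:target}. We do not identify exact minimizers at finite $n$.

\subsection{Prior work on sharp vertex-isoperimetric inequalities}

For powers of a general graph, Alon, Boppana and Spencer~\cite{ABS} introduced the spread constant. They showed that the largest value of $1-\mu(N_r(A))$ over sets with $\mu(A)\ge1/2$ is $\exp\{-(1+o(1))r^2/(2n\sigma_G^2)\}$ when $\sqrt n\ll r\ll n$. For $r=1$, Bobkov, Houdr\'e and Tetali~\cite{BHT} obtained bounds of order $n^{-1/2}$. Sharp results exist for special factors. Besides those above, Harper~\cite{H99} solved a continuous version of the problem for products of complete graphs, and Bobkov and G\"otze~\cite{BG} treated monotone sets in biased cubes.

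For the slice, Bollob\'as and Leader~\cite{BL04} conjectured that the boundary is minimized by threshold families $\{x:\sum_{i\in T}x_i\ge j\}$, or by sets lying between two consecutive ones. Christofides, Ellis and Keevash~\cite{CEK} proved
\[
 \mu(\partial A)\ge c\sqrt{\frac{n}{k(n-k)}}\;\mu(A)(1-\mu(A))
\]
with an absolute constant $c>0$. This is within a constant factor of the truth for densities bounded away from zero and one. We close that factor, and our matching sets have the conjectured form.

For permutations, the classical bound is Maurey's~\cite{Mau}. As far as we know, \eqref{eq:target} is new for general powers, for slices and for permutations.

\subsection{A brief summary of the continuation argument}

The continuation probability of~\cite{RM} is a translate of $F(v,x)=\Phi(x/\sqrt v)$. We use its slope. If $a=F(v,x)$, then
\[
 \ell=F_x(v,x)=I(a)/\sqrt v
\]
is the boundary that a set of density $a$ should have when variance $v$ remains. Expose one coordinate, and write the new density as $a+\ell\xi$. Since $F_x$ also solves the heat equation, charging the observed square $\xi^2$ to the budget leaves no quadratic term:
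\[
 \frac{I(a+\ell\xi)}{\sqrt{v-\xi^2}}
 =\ell\Big\{1-\frac{\Phi^{-1}(a)\,\xi}{\sqrt v}
 +\underbrace{\frac{\xi^2}{2v}-\frac{\xi^2}{2v}}_{0}+\text{remainder}\Big\}.
\]
The linear term has mean zero. It remains to bound the observed variance $\E\xi^2$, and for this we may assume that the boundary is less than $\ell$. We may also choose the coordinate after seeing the set, or choose it at random. That freedom produces the constants for slices and permutations.

\subsection{Paper outline}

Section~\ref{sec:cont} proves the continuation inequality. Sections~\ref{sec:prod}, \ref{sec:slice} and~\ref{sec:perm} apply it to products, slices and permutations. Section~\ref{sec:eff} proves \eqref{eq:target} and its consequences. Appendix~\ref{app:perm} proves two lemmas on permutations, and Appendix~\ref{app:sets} constructs matching sets of every size.

\section{A Gaussian continuation inequality for vertex boundaries}\label{sec:cont}

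In Sections~\ref{sec:cont}--\ref{sec:perm}, fix a tolerance $\delta\in(0,1)$ and put
\[
 \kappa=1+\sqrt{2\log(1/\delta)}.
\]
A graph \emph{has scale $s$} if
\[
 \mu(\partial A)\ge I(\mu(A))/s-\delta\qquad\text{for every }A\subset\Omega.
\]
A graph with one vertex has every positive scale.

\subsection{A cubic remainder for the Gaussian profile}

We use $I'=-\Phi^{-1}$, $I''=-1/I$, and the standard bounds
\begin{equation}\label{eq:mills}
 t\le\frac{\phi(t)}{1-\Phi(t)}\le1+t,\qquad t\ge0.
\end{equation}

\begin{lemma}[Profile inequality]\label{lem:profile}
Suppose $I(a)>\delta$ and $z\in[0,1]$. Put $\zeta=\Phi^{-1}(a)$ and $\theta=\kappa|z-a|/I(a)$. Then $1+|\zeta|\le\kappa$ and
\begin{equation}\label{eq:lin}
 I(z)\ge(1-\theta)I(a).
\end{equation}
If $\theta\le1$, then also
\begin{equation}\label{eq:cubic}
 I(z)\ge I(a)-\zeta(z-a)-(1+\theta)\frac{(z-a)^2}{2I(a)}.
\end{equation}
\end{lemma}
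\begin{proof}
The bound on $\zeta$ follows from $e^{-\zeta^2/2}>\delta$. Let $a_*=\min\{a,1-a\}$. Since $I$ is concave and vanishes at both endpoints, $I(z)\ge(1-|z-a|/a_*)I(a)$. By \eqref{eq:mills}, $I(a)\le\kappa a_*$, which gives \eqref{eq:lin}.

Now apply \eqref{eq:lin} at the points $a+t(z-a)$. The remainder in Taylor's formula has size
\[
 (z-a)^2\int_0^1\frac{(1-t)\,dt}{I(a+t(z-a))}
 \le\frac{(z-a)^2}{I(a)}\int_0^1\frac{1-t}{1-t\theta}\,dt.
\]
The last integral is convex in $\theta$. It equals $1/2$ at $\theta=0$ and $1$ at $\theta=1$, so it is at most $(1+\theta)/2$.
\end{proof}

\subsection{The guarded continuation step}

A \emph{random section} is a random nonempty set $C\subset\Omega$ with $\E\mu(\cdot\mid C)=\mu$. We regard $C$ as an induced subgraph with the conditional measure. For a set $A$, write
\[
 a=\mu(A),\qquad b=\mu(\partial A),\qquad Z=\mu(A\mid C),\qquad \beta=\mu(\partial A\mid C).
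\]
Then $\E Z=a$ and $\E\beta=b$. The boundary of $A\cap C$ inside $C$ is contained in $\partial A$. Hence $\beta\ge I(Z)/s'-\delta$ whenever $C$ has scale $s'$.

Our scales will have the form
\begin{equation}\label{eq:scale}
 \boxed{\ s=\underbrace{\sqrt V}_{\text{variance budget}}+\underbrace{B}_{\text{reserve}},\qquad
 \ell=\frac{I(a)}{s},\qquad \xi=\frac{Z-a}{\ell}.\ }
\end{equation}

\begin{theorem}[Continuation step]\label{thm:step}
Let $V>0$, $R\ge2$, $M\ge0$ and $B\ge M+2R\kappa$. Use the notation \eqref{eq:scale} and suppose $\ell>\delta$. Assume that each section $C$ has scale $\sqrt{V'}+B$, where $V'\in[0,V]$ may depend on $C$. Assume also:
\begin{enumerate}
 \item[\textup{(G)}] every section satisfies $|\xi|\le R$ or $\beta\ge\ell|\xi|$;
 \item[\textup{(V)}] $\E[\xi^2\ind\{|\xi|\le R\}]\le(1+M/\sqrt V)\,\E(V-V')$.
\end{enumerate}
Then $b\ge\ell-\delta$.
\end{theorem}

Condition (G) is the guard: a large increment must come with a large boundary. Condition (V) says that the budget released by the section nearly covers the observed variance.

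\begin{proof}
Put $v=s^2$, $w=(\sqrt{V'}+B)^2\le v$ and $\eta=R\kappa/s\le1/2$. Since $s>1$, we have $I(a)>\delta$, and Lemma~\ref{lem:profile} applies with $z=Z$ and $\theta=\kappa|\xi|/s$. We first show that every section satisfies
\begin{equation}\label{eq:drift}
 \frac{\beta+\delta}{\ell}\ge1-\frac{\zeta\xi}{s}
 +\frac{(1-\eta)(v-w)-(1+\eta)\xi^2\ind\{|\xi|\le R\}}{2v}.
\end{equation}

\noindent\textbf{Step 1: small increments.}
If $|\xi|\le R$, then $\theta\le\eta$. The scale of $C$ gives
\[
 \frac{\beta+\delta}{\ell}\ge\frac{I(Z)}{I(a)}\sqrt{\frac vw}
 \ge\frac{I(Z)}{I(a)}+\frac{I(Z)}{I(a)}\cdot\frac{v-w}{2v}.
\]
Apply \eqref{eq:cubic} to the first term and \eqref{eq:lin} to the second. This is \eqref{eq:drift}.

\medskip\noindent\textbf{Step 2: large increments.}
Suppose $|\xi|>R\ge2$. Since $|\zeta|/s\le\kappa/s\le1/4$, the right side of \eqref{eq:drift} is at most $3/2+|\xi|/4\le|\xi|$. The left side is at least $|\xi|$ by (G).

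\medskip\noindent\textbf{Step 3: pay the remainder.}
Take expectations in \eqref{eq:drift}; the linear term vanishes. Note that
\[
 v-w=(V-V')+2B(\sqrt V-\sqrt{V'})\ge(V-V')\,s/\sqrt V.
\]
By (V), the expected numerator of the last fraction in \eqref{eq:drift} is at least
\[
 \frac{\E(V-V')}{\sqrt V}\big\{(1-\eta)s-(1+\eta)(\sqrt V+M)\big\}.
\]
Because $\eta s=R\kappa$ and $\sqrt V+M\le s$, the expression in braces is at least $B-M-2R\kappa\ge0$. Therefore $b+\delta\ge\ell$.
\end{proof}

Each application below is an induction on the number of coordinates. We suppose that a set $A$ violates the claimed scale, so that
\begin{equation}\label{eq:contra}
 b+\delta<\ell.
\end{equation}
In particular $b<\ell$ and $\delta<\ell$. We then find a random section satisfying (G) and (V), and Theorem~\ref{thm:step} contradicts \eqref{eq:contra}.

\subsection{Relation to Bobkov's inequality}

Induction on coordinates using $II''=-1$ is due to Bobkov~\cite{Bob}, and Barthe and Maurey~\cite{BM} give a martingale form of his argument. That method controls a Euclidean norm of the gradient through an exact two-point inequality. Theorem~\ref{thm:step} controls the vertex boundary itself and allows an error at each step. Its variance clock, its separate treatment of large increments and its reserve follow the guarded drift lemma of~\cite{RM}. We use the design of that lemma, but none of the results of that paper.

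\section{Variance-adaptive isoperimetry in products of graphs}\label{sec:prod}

In a product, a jump in density between adjacent sections creates boundary. The induction will force all sections to have nearly the same boundary, so $\xi$ is nearly Lipschitz on the exposed factor.

\begin{theorem}[Products]\label{thm:prod}
Let $G_1,\ldots,G_n$ be connected graphs with at least two vertices. Give each a probability measure whose atoms are all at least $p>0$, and let $\sigma_i^2$ be its spread constant. Under the product measure, every set $A$ in the Cartesian product satisfies
\[
 \mu(\partial A)\ge\frac{I(\mu(A))}{(\sum_i\sigma_i^2)^{1/2}+4\kappa p^{-3}}-\delta.
\]
\end{theorem}
\begin{proof}
The empty product has one vertex. For $n\ge1$, put $V=\sum_i\sigma_i^2$ and $B=4\kappa p^{-3}$, and assume \eqref{eq:contra}. Take the section $\{x_n=y\}$, with $y$ drawn from the last factor, and let $V'=V-\sigma_n^2$.

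If $y$ and $y'$ are adjacent, changing the last coordinate from $y'$ to $y$ maps $A$ into $A\cup\partial A$. Hence
\begin{equation}\label{eq:jump}
 Z(y')-Z(y)\le\beta(y).
\end{equation}
Now $\beta(y)\le b/p\le\ell/p$, and $G_n$ has at most $1/p$ vertices. As $\E\xi=0$, it follows that $|\xi|\le R:=p^{-2}$. This proves (G).

Let $\eta=R\kappa/s$. The induction hypothesis and \eqref{eq:lin} give $\beta+\delta\ge I(Z)/s\ge(1-\eta)\ell$. Thus $\beta+\delta-(1-\eta)\ell$ is nonnegative, and by \eqref{eq:contra} its mean is at most $\eta\ell$. Each of its values is therefore at most $\eta\ell/p$, so
\[
 \beta\le(1+t)\ell,\qquad t=\eta/p=\kappa p^{-3}/s\le1/4.
\]
By \eqref{eq:jump}, $\xi/(1+t)$ is Lipschitz on $G_n$. Consequently
\[
 \E\xi^2\le(1+t)^2\sigma_n^2\le(1+3\kappa p^{-3}/\sqrt V)(V-V').
\]
This is (V) with $M=3\kappa p^{-3}$. Finally $M+2R\kappa\le B$, because $p\le1/2$.
\end{proof}

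\section{Choosing the coordinate halves the scale on a slice}\label{sec:slice}

Exposing the coordinates of $J(n,k)$ in a fixed order can produce jumps of size about $\ell$. This would give twice the correct scale. However, the jumps of the $n$ coordinates sum to zero, and we will show that their average size is at most about $\ell/2$.

\begin{theorem}[Slices]\label{thm:slice}
For $n\ge1$ and $0\le k\le n$, every $A\subset J(n,k)$ satisfies
\[
 \mu(\partial A)\ge\frac{I(\mu(A))}{\sqrt{k(n-k)/(4n)}+44\kappa}-\delta.
\]
\end{theorem}
\begin{proof}
The slices with $k\in\{0,n\}$ have one vertex. Otherwise we may assume $1\le k\le n/2$, by complementation. Put $\alpha=k/n$, $V=n\alpha(1-\alpha)/4$ and $B=44\kappa$, and assume \eqref{eq:contra}. Define
\[
 \Delta_i=\mu(A\mid x_i=1)-\mu(A\mid x_i=0).
\]
Then $\E[\ind_A(x_i-\alpha)]=\alpha(1-\alpha)\Delta_i$, so $\sum_i\Delta_i=0$. For $i\ne j$, exchanging coordinates $i$ and $j$ maps $A\cap\{x_i=1,x_j=0\}$ into $(A\cup\partial A)\cap\{x_i=0,x_j=1\}$. Hence
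\begin{equation}\label{eq:swap}
 \E[\ind_A(x_i-x_j)]\le\E[\ind_{\partial A}(1-x_i)x_j].
\end{equation}

\noindent\textbf{Step 1: a crude bound.}
Choose $i$ with $\Delta_i\ge0$ and sum \eqref{eq:swap} over $j\ne i$. This gives $n\alpha(1-\alpha)\Delta_i\le kb$, so $0\le\Delta_i\le2\ell$.

\medskip\noindent\textbf{Step 2: the sharp bound.}
Let $T=\{i:\Delta_i>0\}$, $t=|T|$ and $D=\sum_{i\in T}(x_i-\alpha)$. Sum \eqref{eq:swap} over $i\in T$ and $j\notin T$. The left side becomes $n\E[\ind_AD]=2V\sum_i|\Delta_i|$. On the right, $\ind_{\partial A}$ is multiplied by
\[
 \{(1-\alpha)t-D\}\{\alpha(n-t)-D\}\le nV+2n|D|.
\]
Therefore
\begin{equation}\label{eq:mean}
 \frac1n\sum_i|\Delta_i|\le\frac b2+\frac{\E[\ind_{\partial A}|D|]}{V}.
\end{equation}
Hoeffding's inequality for sampling without replacement~\cite{Hoe} gives $\mathbb P(|D|>u)\le2e^{-2u^2/k}$. This is at most $2e^{-u^2/(4V)}$, since $k\le8V$. With $u_0=2\sqrt{V\log(1/\delta)}$,
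\[
 \E[\ind_{\partial A}|D|]\le u_0b+\E(|D|-u_0)_+
 \le u_0b+2\delta\sqrt{\pi V}\le4\kappa\ell\sqrt V.
\]
By \eqref{eq:mean}, some coordinate has $|\Delta_i|\le\frac\ell2(1+8\kappa/\sqrt V)$.

\medskip\noindent\textbf{Step 3: expose the best coordinate.}
Choose $i$ minimizing $|\Delta_i|$, and put $\rho=|\Delta_i|/\ell$. Steps 1 and 2 give $\rho\le2$ and
\[
 4\rho^2\le\min\{16,(1+8\kappa/\sqrt V)^2\}\le1+40\kappa/\sqrt V.
\]
The last inequality follows by considering separately $8\kappa/\sqrt V\le3$ and $8\kappa/\sqrt V>3$.

Take the section determined by $x_i$. It is $J(n-1,k-1)$ with probability $\alpha$ and $J(n-1,k)$ otherwise. The respective values of $V-V'$ are
\[
 \frac{n(1-\alpha)^2}{4(n-1)}\qquad\text{and}\qquad\frac{n\alpha^2}{4(n-1)},
\]
so $\E(V-V')\ge\alpha(1-\alpha)/4$. Also $\xi=\Delta_i(x_i-\alpha)/\ell$, so $|\xi|\le2$ and $\E\xi^2=\alpha(1-\alpha)\rho^2$. Thus (G) and (V) hold with $R=2$ and $M=40\kappa$.
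\end{proof}

\section{Variance $1/12$ per step suffices for permutations}\label{sec:perm}

For permutations we expose the value at a random position. The increments then form an $n\times n$ matrix with zero row and column sums. A transposition moves between opposite diagonals of a rectangle in this matrix. For a matrix $c$, define
\[
 r_c(i,j,y,z)=c_{iy}+c_{jz}-c_{iz}-c_{jy},\qquad
 \varepsilon(c)^2=\avg_{i,j,y,z\in[n]}(|r_c|-1)_+^2.
\]
The first lemma shows that a small boundary makes most rectangle differences at most about one. The second turns this into a variance bound. Both are proved in Appendix~\ref{app:perm}.

\begin{lemma}[Small boundary controls rectangles]\label{lem:rect}
Let $n\ge6$, $A\subset\Sym_n$ and $\ell>0$, with $\mu(\partial A)\le\ell$. The matrix
\[
 c_{iy}=\frac{n-1}{n\ell}\{\mu(A\mid\pi(i)=y)-\mu(A)\}
\]
satisfies $\varepsilon(c)\le2\sqrt{3/(n\ell)}+2/(n\ell)$.
\end{lemma}

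\begin{lemma}[Rectangles control variance]\label{lem:twelve}
If all row and column sums of $c$ vanish, then
\[
 \avg_{i,y}\min\{c_{iy}^2,4\}\le\tfrac1{12}+8\varepsilon(c).
\]
\end{lemma}

\begin{theorem}[Permutations]\label{thm:perm}
For $n\ge1$, every $A\subset\Sym_n$ satisfies
\[
 \mu(\partial A)\ge\frac{I(\mu(A))}{\sqrt{n/12}+270/\sqrt\delta}-\delta
 \qquad\text{and}\qquad
 \mu(\partial A)\ge\frac{I(\mu(A))}{2\sqrt n+4\kappa}-\delta.
\]
\end{theorem}

The first bound has the sharp constant. The second remains useful for very small sets.

\begin{proof}
We prove each bound by its own induction, starting from the single vertex of $\Sym_1$. Let $n\ge2$ and assume \eqref{eq:contra} for the scale in question. Take the section $\{\pi(i)=y\}$, with $(i,y)$ uniform on $[n]^2$. It is a copy of $\Sym_{n-1}$.

\medskip\noindent\textbf{Step 1: the guard.}
Exchanging the values $y$ and $y'$ is a bijection between the sections $(i,y')$ and $(i,y)$ that moves each point to a neighbor. Thus
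\[
 Z_{iy'}\le Z_{iy}+\beta_{iy}\qquad\text{for all }y,y'.
\]
Averaging over $y$ gives $\xi\le b/\ell\le1$. Averaging instead over $y'$ gives $\beta\ge-\ell\xi$. So (G) holds with $R=2$.

\medskip\noindent\textbf{Step 2: the second bound.}
Put $Q=\E[\xi^2\ind\{|\xi|\le2\}]$. Since $Q\le4$, condition (V) holds for $V=4n$, $V'=4(n-1)$ and $M=0$. Take $B=4\kappa$.

\medskip\noindent\textbf{Step 3: the first bound.}
Now let $V=n/12$, $V'=(n-1)/12$ and $B=270/\sqrt\delta$. We claim that
\begin{equation}\label{eq:Q}
 Q\le\frac1{12}+\frac{73}{\sqrt{n\delta}}.
\end{equation}
If $n<6$ or $n\delta<1$, this follows from $Q\le4$. Otherwise let $c=\frac{n-1}n\xi$, which has zero row and column sums. Since $\ell>\delta$, Lemma~\ref{lem:rect} gives $\varepsilon(c)\le6/\sqrt{n\delta}$. Also $(n/(n-1))^2\le1+3/n$. By Lemma~\ref{lem:twelve},
\[
 Q\le\Big(1+\frac3n\Big)\Big(\frac1{12}+\frac{48}{\sqrt{n\delta}}\Big),
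\]
which implies \eqref{eq:Q}. Hence (V) holds with $M=253/\sqrt\delta$. Finally $\kappa\le2/\sqrt\delta$, so $M+4\kappa\le B$.
\end{proof}

\section{Gaussian efficiency of the three bounds}\label{sec:eff}

We now choose the tolerance. Let $\sigma$ be as in Table~\ref{tab}, and write $a=\mu(A)\in(0,1)$ and $\zeta=\Phi^{-1}(a)$. For powers and slices with $\sigma\ge2$, take $\delta=I(a)/\sigma^2$. Then $\kappa=O(|\zeta|+\sqrt{\log\sigma})$, and Theorems~\ref{thm:prod} and~\ref{thm:slice} give
\begin{equation}\label{eq:rate1}
 \mu(\partial A)\ge\frac{I(a)}\sigma\Big\{1-O\Big(\frac{|\zeta|+\sqrt{\log\sigma}}{\sigma}\Big)\Big\}.
\end{equation}
The implied constant depends only on $G$ for powers, and it is absolute for slices. For permutations, $\delta=n^{-2/3}$ gives
\begin{equation}\label{eq:rate2}
 \mu(\partial A)\ge\sqrt{12/n}\;I(a)-O(n^{-2/3}).
\end{equation}

\begin{theorem}[Asymptotic solution of the isoperimetric problem]\label{thm:main}
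Consider the powers of a fixed connected graph with at least two vertices, or slices with $\min\{k,n-k\}\to\infty$, or the graphs $\Sym_n$. Use the uniform measure, and let $\sigma\to\infty$ and $f$ be as in Table~\ref{tab}.
\begin{enumerate}
 \item[\textup{(a)}] Equation \eqref{eq:target} holds uniformly for $m/|\Omega|$ in compact subsets of $(0,1)$. The minimum is attained up to $1+o(1)$ by a set $A$ with $\{f\le j\}\subset A\subset\{f\le j+1\}$ for some $j$.
 \item[\textup{(b)}] If $a\in(0,1)$ is fixed and $r/\sigma\to t\in[0,\infty)$, then
 \[
  \min_{\mu(A)\ge a}\mu(N_r(A))\longrightarrow\Phi(\Phi^{-1}(a)+t).
 \]
 \item[\textup{(c)}] The vertex expansion constant satisfies
 \[
  \min_{0<\mu(A)\le1/2}\frac{\mu(\partial A)}{\mu(A)}=(1+o(1))\,\frac{\sqrt{2/\pi}}{\sigma}.
 \]
\end{enumerate}
\end{theorem}
\begin{proof}
(a) The lower bound follows from \eqref{eq:rate1} and \eqref{eq:rate2}. Appendix~\ref{app:sets} constructs the matching sets.

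(b) Fix $\epsilon\in(0,1/2)$ and $T>|\Phi^{-1}(a)|+t$. For large $\sigma$, we have $T\le\epsilon\sigma$, and every set with $|\zeta|\le T$ has boundary at least $(1-\epsilon)\phi(\zeta)/\sigma$. For $h=(1-2\epsilon)/\sigma$,
\[
 \Phi(\zeta+h)-\Phi(\zeta)\le h\,\phi(\zeta)e^{|\zeta|h}\le(1-\epsilon)\phi(\zeta)/\sigma.
\]
So passing to the neighborhood raises $\zeta$ by at least $h$ while $|\zeta|\le T$. After $r$ steps,
\begin{equation}\label{eq:iterate}
 \Phi^{-1}(\mu(N_r(A)))\ge\min\{T,\ \Phi^{-1}(a)+(1-2\epsilon)r/\sigma\}.
\end{equation}
Let $\epsilon\to0$. For the reverse bound, use $N_r(\{f\le j\})\subset\{f\le j+r\}$ and the asymptotic normality of $f$, which follows from \eqref{eq:llt} below.

(c) The upper bound is (a) with $m=\lfloor|\Omega|/2\rfloor$. By concavity, $I(a)/a\ge2I(1/2)=\sqrt{2/\pi}$ for $a\le1/2$. Hence (a) gives the lower bound for sets with $|\zeta|\le T$, for any fixed $T$.

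It remains to treat smaller sets. For every $\delta$, each family has scale $O(\sigma+\kappa)$; for permutations this is the second bound of Theorem~\ref{thm:perm}. Take $\delta=I(a)/(\sigma+|\zeta|)^2$, so that $\kappa=O(\sigma+|\zeta|)$. For large $\sigma$ we obtain $\mu(\partial A)\ge c_0I(a)/(\sigma+|\zeta|)$, with a constant $c_0>0$. By \eqref{eq:mills}, $I(a)\ge|\zeta|a$. Thus
\[
 \sigma\mu(\partial A)/a\ge\tfrac{c_0}2\min\{\sigma,|\zeta|\},
\]
which exceeds $\sqrt{2/\pi}$ when $|\zeta|>T$ and both $T$ and $\sigma$ are large.
\end{proof}

For the cube, (c) gives $\sqrt{8/(\pi n)}$, in agreement with Harper's theorem. It gives $3/\sqrt{\pi n}$ for powers of the triangle, whose spread constant is $2/9$, and $\sqrt{24/(\pi n)}$ for $\Sym_n$.

For powers and slices, \eqref{eq:rate1} permits any $T=o(\sigma)$ in \eqref{eq:iterate}. Every set with $\mu(A)\ge1/2$ therefore satisfies
\[
 \mu(N_r(A))\ge\Phi\big((1-o(1))\,r/\sigma\big)\qquad\text{for }1\le r=o(\sigma^2).
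\]
This contains the concentration bound of~\cite{ABS} for $\sqrt n\ll r\ll n$, and extends it down to a single step.

\section{Conclusion}

A martingale argument that charges each coordinate its worst-case range loses the leading constant in isoperimetry. Charging the observed variance against a Gaussian potential recovers it. The remaining work is one variance estimate for each family. That estimate comes from the spread constant for products, from a well-chosen coordinate for slices, and from rectangle differences for permutations.

We have not settled the exact form of the conjecture of Bollob\'as and Leader, or shown that nearly optimal sets must resemble the level sets in Table~\ref{tab}. For permutations, the first bound of Theorem~\ref{thm:perm} gives the sharp constant only when $\sqrt n\,I(a)\to\infty$. For smaller sets our bound loses a constant factor.

\appendix

\section{Permutations: proofs of the two lemmas}\label{app:perm}

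\subsection{From boundaries to rectangles}

\begin{proof}[Proof of Lemma~\ref{lem:rect}]
We separate the part of $\ind_A$ that is linear in the permutation matrix, and show that the rest is nearly invisible from two positions.

\medskip\noindent\textbf{Step 1: conditioning on two positions.}
For $i\ne j$, let $P_{ij}$ be conditional expectation given $(\pi(i),\pi(j))$. It is the orthogonal projection onto the functions that are right-invariant under a copy of $\Sym_{n-2}$. The average $\bar P$ of these projections commutes with left and right translations. By Schur's lemma and a comparison of traces, $\bar P$ acts on the isotypic component of an irreducible representation $U$ as the scalar $\dim U^{\Sym_{n-2}}/\dim U$.

By the branching rule~\cite{Sag}, the invariant subspace is nonzero only for the partitions $(n)$, $(n-1,1)$, $(n-2,2)$ and $(n-2,1,1)$. Its dimensions are $1,2,1,1$. The corresponding eigenvalues of $\bar P$ are
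\[
 1,\qquad\frac2{n-1},\qquad\frac2{n(n-3)},\qquad\frac2{(n-1)(n-2)}.
\]
For $n\ge6$, the second is at most $3/n$ and the last two are at most $4/n^2$.

\medskip\noindent\textbf{Step 2: the linear part.}
The $(n-1,1)$ component consists of the functions $\sum_id_{i\pi(i)}$, where $d$ has zero row and column sums. Such a function has conditional mean $\frac n{n-1}d_{iy}$ given $\pi(i)=y$. The other nontrivial components are orthogonal to all the indicators $\ind\{\pi(i)=y\}$. It follows that
\[
 \ind_A(\pi)=\mu(A)+\ell\sum_ic_{i\pi(i)}+g(\pi),
\]
where $g$ has no $(n)$ or $(n-1,1)$ component and $\|g\|_2^2\le1/4$. With $b=\mu(\partial A)$, Step 1 gives
\begin{equation}\label{eq:parseval}
 \avg_{i\ne j}\|P_{ij}g\|_2^2\le\frac1{n^2},\qquad
 \avg_{i\ne j}\|P_{ij}\ind_{\partial A}-b\|_2^2\le\frac{3b}n.
\end{equation}

\noindent\textbf{Step 3: exchange two values.}
Fix $i\ne j$. Write $Z(y,z)$, $\beta(y,z)$ and $G(y,z)$ for the conditional means of $\ind_A$, $\ind_{\partial A}$ and $g$ given $\pi(i)=y$ and $\pi(j)=z$. Exchanging the values at $i$ and $j$ is a bijection along edges between the events for $(y,z)$ and $(z,y)$. Hence
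\begin{align*}
 Z(y,z)-Z(z,y)&=\ell\,r_c(i,j,y,z)+G(y,z)-G(z,y),\\
 |Z(y,z)-Z(z,y)|&\le\max\{\beta(y,z),\beta(z,y)\}.
\end{align*}
Since $b\le\ell$, we obtain
\[
 \ell(|r_c|-1)_+\le|\beta(y,z)-b|+|\beta(z,y)-b|+|G(y,z)|+|G(z,y)|.
\]
Take the root mean square over $i\ne j$ and $y\ne z$. By \eqref{eq:parseval}, it is at most $2\sqrt{3b/n}+2/n$. On the remaining indices $r_c=0$. Divide by $\ell$ and use $b\le\ell$ once more.
\end{proof}

\subsection{From rectangles to variance}

\begin{proof}[Proof of Lemma~\ref{lem:twelve}]
The difference of two rows nearly fits in an interval of length one. Each column then becomes the score vector of a weighted tournament. As in Landau's theorem~\cite{Lan}, the scores are most dispersed when the tournament is transitive.

\medskip\noindent\textbf{Step 1: fit each difference into an interval.}
For $i<j$, let $d(y)=c_{iy}-c_{jy}$, so that $r_c=d(y)-d(z)$. By continuity, there is a number $\theta_{ij}$ for which
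\[
 p_+(y)=(d(y)-\theta_{ij}-\tfrac12)_+\qquad\text{and}\qquad
 p_-(y)=(\theta_{ij}-\tfrac12-d(y))_+
\]
have the same average $u_{ij}$. If $p_+(y)$ and $p_-(z)$ are both positive, their sum is $d(y)-d(z)-1$. So in all cases $(|r_c|-1)_+^2\ge4p_+(y)p_-(z)$, and
\[
 (2u_{ij})^2\le\avg_{y,z}(|r_c|-1)_+^2.
\]
Put $\theta_{ji}=-\theta_{ij}$ and $\theta_{ii}=0$. Let $t_{ij}(y)$ be $c_{iy}-c_{jy}-\theta_{ij}$ clipped to $[-1/2,1/2]$. Then $t_{ji}=-t_{ij}$, and the Cauchy--Schwarz inequality gives
\[
 c_{iy}-c_{jy}=\theta_{ij}+t_{ij}(y)+e_{ij}(y),\qquad
 \avg_{i,j,y}|e_{ij}(y)|\le\varepsilon(c).
\]

\noindent\textbf{Step 2: bound the scores.}
Fix $y$. Put $s_i=\avg_jt_{ij}(y)$ and $\|s\|^2=\avg_is_i^2$. Antisymmetry gives
\[
 \|s\|^2=\tfrac12\avg_{i,j}(s_i-s_j)t_{ij}(y)\le\tfrac14\avg_{i,j}|s_i-s_j|.
\]
For the increasing rearrangement $s_{(1)}\le\cdots\le s_{(n)}$,
\[
 \avg_{i,j}|s_i-s_j|=2\avg_i\frac{2i-n-1}{n}\,s_{(i)}\le\frac2{\sqrt3}\|s\|.
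\]
Therefore $\|s\|^2\le1/12$.

\medskip\noindent\textbf{Step 3: recenter the rows.}
Average the decomposition in Step 1 over $j$. The columns of $c$ sum to zero, so the left side becomes $c_{iy}$. Now subtract from each term its average over $y$. This removes the $\theta$ term and leaves $c$ unchanged. We get $c=\tilde s+\tilde e$, with $\avg\tilde s^2\le1/12$ and $\avg|\tilde e|\le2\varepsilon(c)$. The function $x\mapsto\min\{x^2,4\}$ has Lipschitz constant $4$, which completes the proof.
\end{proof}

\section{Matching sets of every size}\label{app:sets}

\noindent\textbf{Step 1: the statistics are Lipschitz and locally normal.}
For powers, consider the polytope of Lipschitz functions on $G$ that vanish at a fixed vertex. Variance is convex, so we may take $X$ to be an extreme point. The edges along which $X$ changes by exactly one then form a connected spanning subgraph, since otherwise one component could be shifted in both directions. Thus $X$ is integer-valued and takes two consecutive values.

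On the slice, $f$ is Lipschitz and hypergeometric, with variance asymptotic to $\sigma^2$.

On $\Sym_n$, exchanging two values raises one entry and lowers the other. One excedance indicator can only rise and the other can only fall, so $f$ is Lipschitz. It has the Eulerian distribution, with variance $(n+1)/12$.

In each case,
\begin{equation}\label{eq:llt}
 \sup_{j\in\mathbb Z}\Big|\sigma\mu(f=j)-\phi\Big(\frac{j-\E f}\sigma\Big)\Big|\longrightarrow0.
\end{equation}
For powers, this is Gnedenko's local limit theorem for iid integer variables with span one and finite variance~\cite[Chapter~VII]{Pet}. The hypergeometric and Eulerian laws have real-rooted generating polynomials, and such laws satisfy the local limit theorem whenever their variance tends to infinity~\cite{Pit}.

\medskip\noindent\textbf{Step 2: a second statistic spreads out each level.}
Let $a=m/|\Omega|$ lie in a fixed compact subset of $(0,1)$. Choose $j$ with $|\{f\le j\}|\le m<|\{f\le j+1\}|$, and put $E=\{f=j+1\}$ and $E'=\{f=j+2\}$. By \eqref{eq:llt}, $j=\E f+O(\sigma)$, and both sets have measure $(1+o(1))I(a)/\sigma$. We need an integer-valued Lipschitz function $g$ with
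\[
 \gamma:=\max_u\mu(g=u\mid E)\longrightarrow0.
\]

For powers, take $g=\sum_{i\le n/2}X(x_i)$. The variables $g$ and $f-g$ are independent with atoms $O(1/\sigma)$, so $\gamma=O(1/\sigma)$.

For slices, take $g=\sum_{i\le n/4}x_i$. Given $E$, it is hypergeometric with variance of order $\sigma^2$, so $\gamma\to0$.

For permutations, let $g$ count the odd $i$ for which $\pi(i)$ is odd. Call the positions $\{2i-1,2i\}$ a \emph{free pair} if their two values have different parities and neither equals $2i$. Exchanging the values in a free pair preserves $f$ and the collection of free pairs, and changes $g$ by one. On each orbit of these exchanges, $g$ is therefore a constant plus a symmetric binomial variable, with one trial for each free pair. The number of free pairs has mean $n/4+O(1)$ and changes by at most two along an edge. By the Azuma--Hoeffding bound in the introduction, it exceeds $n/8$ outside a set of measure $e^{-\Omega(n)}$. Hence $\gamma=O(n^{-1/2})$.

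\medskip\noindent\textbf{Step 3: fill part of a level.}
Write $m-|\{f\le j\}|=\theta|E|$. List $E$ in increasing order of $g$, and let $D$ be a uniformly random cyclic interval of $\theta|E|$ points in this list. The set $A=\{f\le j\}\cup D$ has size $m$. Its boundary lies in the union of $E\setminus D$ and the points of $E'$ adjacent to $D$.

For $x\in E'$, the neighbors of $x$ in $E$ have $g$-values within one of $g(x)$. They lie in a block of at most $3\gamma|E|$ consecutive points, which $D$ meets with probability at most $\theta+3\gamma$. Some choice of $D$ therefore gives
\[
 \mu(\partial A)\le(1-\theta)\mu(E)+(\theta+3\gamma)\mu(E')=(1+o(1))\,\frac{I(a)}\sigma.
\]
This completes the proof of Theorem~\ref{thm:main}(a).\qed

\end{document}
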